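\documentclass[reqno,11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\DeclareMathOperator*{\Exp}{\mathbf{E}}
\DeclareMathOperator*{\Prob}{\mathbf{P}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Inf}{Inf}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\poly}{poly}
\newcommand{\moo}{\{-1,1\}}
\newcommand{\cube}{\moo^{n}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\I}{\mathbf{I}}
\newcommand{\iu}{\mathbf{i}}
\newcommand{\Res}{\mathcal{R}}

\begin{document}

\title{Bounded Independence Fools Threshold Functions of High Degree}
\author{Claude}
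\date{Autonomous unpublished manuscript}

\begin{abstract}
We study pairs of polynomials that enclose a threshold function at every point and are close to each other on average. Such a pair exists in degree $k$ precisely when the function cannot tell $k$-wise independent bits from uniform ones. Our main result is that every function $f\colon\cube\to\moo$ with a pointwise approximant of degree $d$ and error $1-1/W$ is $\epsilon$-fooled by $k$-wise independence for
$k=\poly(d,\log W,\log(1/\epsilon))/\epsilon^{2}$.
This covers all degree-$d$ polynomial threshold functions with integer weights summing to at most $W$. Earlier bounds for such functions were at least exponential in $d$.

As an application, we prove that $\widetilde O(d^{7}/\epsilon^{2})$ Gaussian moments determine the bias of \emph{every} degree-$d$ polynomial threshold function to within $\epsilon$. We also extend Braverman's theorem, showing that polylogarithmic independence fools $\mathsf{AC}^{0}$ circuits with polylogarithmically many majority gates. This gives a pseudorandom generator with polylogarithmic seed length for these circuits, where the best previous seed length for a single majority gate was $2^{O(\sqrt{\log n})}$.
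\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The approximation of threshold functions by real polynomials is a basic tool in circuit complexity, communication complexity, and learning theory. Its most demanding form is pointwise approximation. For $f\colon\cube\to\moo$, write
\[
E(f,d)=\min\{\|f-p\|_{\infty}:\deg p\le d\}.
\]
Threshold functions resist this kind of approximation. Sherstov's ``hardest halfspace''~\cite{She19} is an explicit linear threshold function $h$ with $E(h,d)\ge1-2^{-\Omega(n)}$ for all $d$ up to a constant fraction of $n$. Even the majority function needs degree $\Omega(n)$ for error $1/3$.

One is therefore led to relax the error to an average while keeping a guarantee at every point. Polynomials $q^{-},q^{+}$ are said to \emph{$\epsilon$-sandwich} $f$ if
\[
q^{-}(x)\le f(x)\le q^{+}(x)\ \text{ for all }x,\qquad\qquad\Exp[q^{+}(U)-q^{-}(U)]\le\epsilon,
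\]
where $U$ is uniform on $\cube$. This notion has an exact dual. A random string $X\in\cube$ is \emph{$k$-wise independent} if any $k$ of its coordinates are uniformly distributed. We say that $k$-wise independence \emph{$\epsilon$-fools} $f$ if $|\Exp f(X)-\Exp f(U)|\le\epsilon$ for every such $X$. Up to a factor of two in $\epsilon$, this happens if and only if $f$ is $\epsilon$-sandwiched in degree $k$~\cite{Baz09}. Since $X$ can be sampled with $O(k\log n)$ random bits~\cite{ABI86}, every sandwiching theorem yields a pseudorandom generator.

Bounded independence leaves a great deal of freedom. A key step in~\cite[Section~4.2]{She19} constructs $\Omega(n)$-wise independent distributions on which a certain linear form has any prescribed residue modulo $m=2^{\Omega(n)}$. Our subject is the opposite end of the binary expansion. How much independence is needed to control the \emph{sign} of a polynomial of degree $d$?

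\subsection{From weak approximation to sandwiching}

For halfspaces, Diakonikolas et al.~\cite{DGJSV10} proved that $k=O(\epsilon^{-2}\log^{2}(1/\epsilon))$ suffices. This is optimal up to logarithmic factors, already for the majority function. Diakonikolas, Kane, and Nelson~\cite{DKN10} obtained $k=\poly(1/\epsilon)$ for degree $2$. Kane~\cite{Kan11} then handled every fixed degree, with $k=O_{d}(\epsilon^{-2^{O(d)}})$. Generators tailored to polynomial threshold functions on the cube~\cite{MZ13,Kan17} have a better dependence on $\epsilon$, but their seed length is still at least exponential in $d$. None of these bounds is nontrivial at degree $d=\log n$, even for polynomials with coefficients $0,\pm1$. Whether the independence can be polynomial in $d$ has, to our knowledge, remained open both on the cube and in Gaussian space.

We obtain a polynomial bound for every function whose pointwise approximation error is separated from $1$ by even an exponentially small amount.

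\begin{thm}\label{thm:MAIN}
Let $d\ge1$, $W\ge2$, and $0<\epsilon\le1/2$. Let $f\colon\cube\to\moo$ satisfy $E(f,d)\le1-1/W$. Then $f$ is $\epsilon$-fooled by $k$-wise independence for some
\[
k=O\left(\frac{d^{2}}{\epsilon^{2}}\left(\log W+d\log\frac{d}{\epsilon}\right)^{5}\right).
\]
\end{thm}

\noindent The hypothesis holds for $f=\sgn p$ whenever $p$ is a nowhere vanishing polynomial of degree $d$ whose coefficients are integers with absolute values summing to at most $W$. The bound does not depend on $n$, and its dependence on $\epsilon$ is optimal up to logarithmic factors. In complexity-theoretic terms, the theorem says that polylogarithmic independence fools the query analogue of $\mathsf{PP}$, the class of computations with \emph{weakly unbounded} error.

\subsection{Arbitrary real coefficients}

In Gaussian space, no hypothesis on the coefficients is needed. Let $G$ be a standard Gaussian vector in $\R^{n}$.

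\begin{thm}\label{thm:MAIN-gauss}
Let $d\ge1$ and $0<\epsilon\le1/2$. For some $k=O(d^{7}\epsilon^{-2}\log^{5}(d/\epsilon))$, every random vector $Y\in\R^{n}$ that has the same moments as $G$ up to degree $k$ satisfies
\[
|\Prob[p(Y)\ge0]-\Prob[p(G)\ge0]|\le\epsilon
\]
for all real polynomials $p$ of degree at most $d$.
\end{thm}

\noindent The bound of~\cite{Kan11} for this problem is $O_{d}(\epsilon^{-2^{O(d)}})$. Generators for Gaussian threshold functions with seed length quasipolynomial~\cite{OST20} and then polynomial~\cite{KM22} in $d$ were known. They add up many independent samples from a moment-matching distribution, and their analysis does not give sandwiching polynomials. Theorem~\ref{thm:MAIN-gauss} shows that one sample is enough.

On the cube, arbitrary coefficients are more delicate because a polynomial can be extremely small, relative to its norm, on a constant fraction of the inputs. Here we obtain a singly exponential bound.

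\begin{thm}\label{thm:MAIN-weights}
Let $d\ge1$ and $0<\epsilon\le1/2$. For some $k=(d/\epsilon)^{O(d)}$, every $k$-wise independent $X\in\cube$ satisfies $|\Prob[p(X)\ge0]-\Prob[p(U)\ge0]|\le\epsilon$ for all real polynomials $p$ of degree at most $d$.
\end{thm}

\noindent We do not know how to make this last bound polynomial in $d$. Remark~\ref{rem:barrier} explains where our method needs a bound on the weights.

\subsection{Circuits with majority gates}

Linial and Nisan~\cite{LN90} conjectured that polylogarithmic independence fools $\mathsf{AC}^{0}$. Bazzi~\cite{Baz09} proved the depth-two case, and Braverman~\cite{Bra10} settled the conjecture. Allowing one majority gate at the output gives a class whose lower bounds date back to Aspnes et al.~\cite{ABFR94}, but whose derandomization has lagged far behind. The generators of Luby, Veli\v{c}kovi\'c, and Wigderson~\cite{LVW93}, Viola~\cite{Vio07}, and Servedio and Tan~\cite{ST18} have seed length $2^{O(\sqrt{\log n})}$ for polynomial size and constant error. As far as we know, nothing better was available even for a majority of conjunctions. We prove:

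\begin{thm}\label{thm:MAIN-circuits}
Let $m\ge2$ and $0<\epsilon\le1/2$. Let $f$ be computed by a circuit of depth $h$ with at most $2^{m}$ wires, consisting of AND, OR, and NOT gates and at most $m$ majority gates in arbitrary positions. Then $f$ is $\epsilon$-fooled by $k$-wise independence for some
\[
k=\frac{(m\log(1/\epsilon))^{O(1)}}{\epsilon^{2}},
\]
where the exponent depends only on $h$.
\end{thm}

\noindent Thus, for constant-depth circuits of quasipolynomial size with polylogarithmically many majority gates, there is an explicit generator with seed length $\poly(\log n,\log(1/\epsilon))/\epsilon^{2}$. The generator of~\cite{ST18} remains preferable for very small $\epsilon$, and it also allows top gates that we do not treat.

\subsection{Proof overview}

The obvious way to sandwich $\sgn p$ is to compose $p$ with a univariate approximant for the sign function. This fails because $p(U)$ can have tails so heavy that its moments do not determine its distribution. Earlier proofs respond by decomposing $p$ into better behaved polynomials, at a cost that is at least exponential in $d$. Our proof uses no decomposition. It has two components.

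\subsubsection*{Approximate inversion}
Let $Q$ be a complex polynomial with $|Q|\ge1$ on the cube. Suppose that we can find a low-degree polynomial $q$ for which the residual $e=1-Qq$ has small $L_{2}$ norm. The identity
\[
\frac{1}{Q}=q(1+e)+\frac{e^{2}}{Q}
\]
shows that $q(1+e)$ approximates $1/Q$ at \emph{every} point with error at most $|e|^{2}$. The error bound is itself a low-degree polynomial with small mean. Hence $1/Q$ is sandwiched. Taking $Q=p/\lambda+\iu$ sandwiches $\lambda p/(p^{2}+\lambda^{2})$, and the sign of $p$ is essentially an integral of these functions over $O(\log(W/\epsilon))$ scales $\lambda$.

Two classical ideas are at work here. The integral is a continuous relative of Newman's rational approximation~\cite{New64}. The condition on the residual is a quantitative, multivariate form of the criterion for a moment problem to be determinate, namely, that the polynomial multiples of $t+\iu$ be dense in $L_{2}$; see~\cite{Sim98}.

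To find $q$, we pick a random set $S$ of variables, each with probability $\eta$, and take the best inverse of $Q$ among the functions that do not depend on the variables in $S$. We then average over $S$. The Fourier spectrum of the average decays exponentially, so that truncating it causes an exponentially small error. As in Braverman's proof~\cite{Bra10}, an error this small survives multiplication by a function of large norm. The construction succeeds if $Q$ is nearly constant on a typical subcube with free variables $S$.

\subsubsection*{Random restrictions}
The second component proves exactly this, with $\eta$ inverse polynomial in $d$ and $\log W$ (Theorem~\ref{thm:restriction}). It is essential that the restricted polynomial have small \emph{variance} relative to its norm. Being nearly constant at most points of the subcube would not be enough, since the remaining points could carry all of the norm. Kelley and Meka~\cite{KM22} proved a result of this kind in Gaussian space. On the cube, the restriction lemma of Kabanets, Kane, and Lu~\cite{KKL17} has an exponential dependence on $d$.

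We start from an eigenvalue comparison, which shows that the direction of a vector-valued polynomial rarely changes along an edge of the cube. This step is inspired by the recent proof of the asymptotic Gotsman--Linial conjecture~\cite{Ope26}, and we claim no priority for the idea of counting dimensions of polynomial spaces in this setting. We prove the form that we need from scratch. Passing from most points to the variance by hypercontractivity alone would cost a factor of $2^{O(d)}$. We avoid this loss by splitting the free variables into two random halves. A long monomial almost always meets both halves, and it is then charged to a polynomial of lower degree under a sparser restriction. Only short monomials remain, and for those hypercontractivity costs a constant.

\section{Preliminaries}

\subsection{Notation}

The functions $\log$ and $\ln$ are the logarithms to base $2$ and base $\mathrm e$. The imaginary unit is $\iu$, and $\I[\,\cdot\,]$ is the indicator of a condition. Implied constants are absolute unless stated otherwise. For $d\ge1$, $W\ge2$, and $0<\epsilon\le1/2$, we put
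\[
L(d,W,\epsilon)=\log W+d\log\frac{d}{\epsilon}.
\]
This quantity $L$ is at least $2$ and at least $d\log(2d)$. Considering the cases $L\le4d^{2}$ and $L>4d^{2}$ separately, one obtains
\begin{equation}\label{eq:dlogL}
d\log L=O(L).
\end{equation}

We work with vector-valued functions $P\colon\cube\to\R^{r}$ and identify $\C$ with $\R^{2}$. The Euclidean norm on $\R^{r}$ is $\|\cdot\|$, and $\|P\|_{b}=(\Exp\|P(U)\|^{b})^{1/b}$. Every such function has a Fourier expansion $P=\sum_{A}\hat P(A)\chi_{A}$, where $\chi_{A}(x)=\prod_{i\in A}x_{i}$ and $\hat P(A)\in\R^{r}$. Its degree is the largest $|A|$ with $\hat P(A)\ne0$. We write
\[
\Var P=\sum_{A\ne\varnothing}\|\hat P(A)\|^{2},\qquad\qquad\Inf_{i}P=\sum_{A\ni i}\|\hat P(A)\|^{2}.
\]

A random restriction $\rho\sim\Res_{\eta}$ leaves each variable free with probability $\eta$, independently, and gives uniformly random values to the others. If $S$ is the set of free variables, the restricted function $P_{\rho}$ is defined on $\moo^{S}$.

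\subsection{Hypercontractivity}

The following inequality is standard for $r=1$; see~\cite[Chapter~9]{OD14}. The general case follows from $\|P\|_{b}^{2}=\|\sum_{j}P_{j}^{2}\|_{b/2}\le\sum_{j}\|P_{j}\|_{b}^{2}$.

\begin{fact}[Bonami]\label{fact:hyper}
For every $P\colon\cube\to\R^{r}$ and $b\ge2$,
\[
\|P\|_{b}^{2}\le\sum_{A}(b-1)^{|A|}\|\hat P(A)\|^{2}.
\]
\end{fact}

\noindent In particular, $\|P\|_{4}^{4}\le9^{d}\|P\|_{2}^{4}$ when $\deg P\le d$. Together with H\"older's inequality $\|P\|_{2}^{3}\le\|P\|_{1}\|P\|_{4}^{2}$, this gives
\begin{equation}\label{eq:2-vs-1}
\|P\|_{2}\le3^{d}\|P\|_{1}.
\end{equation}

\subsection{Bounded independence}

A random string $X$ is $k$-wise independent if and only if $\Exp q(X)=\Exp q(U)$ for all polynomials $q$ of degree at most $k$. Linear programming duality gives the following; see~\cite{Baz09}.

\begin{fact}[Bazzi]\label{fact:duality}
For every $\phi\colon\cube\to\R$, the maximum of $\Exp\phi(X)$ over $k$-wise independent $X$ equals the minimum of $\Exp q(U)$ over polynomials $q\ge\phi$ of degree at most $k$.
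\end{fact}

\subsection{Anticoncentration}

The next two results, from~\cite{CW01} and~\cite[Theorem~2.1]{MOO10}, are used only in Section~\ref{sec:main}.

\begin{fact}[Carbery and Wright]\label{fact:CW}
Let $p$ be a nonzero polynomial on $\R^{n}$ of degree at most $d$. Then for all $\alpha>0$,
\[
\Prob\left[|p(G)|\le\alpha\,(\Exp p(G)^{2})^{1/2}\right]=O(d\alpha^{1/d}).
\]
\end{fact}

\begin{fact}[Mossel, O'Donnell, and Oleszkiewicz]\label{fact:MOO}
Let $p$ be a multilinear polynomial of degree at most $d$ with $\Var p=1$ and $\Inf_{i}p\le\tau$ for all $i$. Then
\[
\sup_{t}\,|\Prob[p(U)\le t]-\Prob[p(G)\le t]|=O(d\tau^{1/(8d)}).
\]
\end{fact}

\subsection{Constant-depth circuits}

The size of a circuit is its number of wires. We need two results, from~\cite{Bra10} and~\cite{Bei94}, for Theorem~\ref{thm:MAIN-circuits} only.

\begin{fact}[Braverman]\label{fact:braverman}
Every circuit of depth $h$ and size $s$ with AND, OR, and NOT gates is $\delta$-fooled by $(\log(s/\delta))^{O(h^{2})}$-wise independence.
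\end{fact}

\begin{fact}[Beigel]\label{fact:beigel}
Let $f$ be computed by a constant-depth circuit of size at most $2^{m}$ with AND, OR, and NOT gates and at most $m$ majority gates. Then $f$ is computed by a constant-depth circuit of size $2^{m^{O(1)}}$ with AND, OR, and NOT gates and a single majority gate, which is at the output.
\end{fact}

\section{Random restrictions}\label{sec:restrictions}

In this section we show that a random restriction makes a polynomial nearly constant in the $L_{2}$ sense. We first control the direction of a vector-valued polynomial, then its value, and finally its variance.

\subsection{Direction along an edge}

For nonzero vectors $a,b$, let
\[
\sigma(a,b)=1-\frac{\langle a,b\rangle^{2}}{\|a\|^{2}\|b\|^{2}}
\]
be the squared sine of the angle between them. Let $z^{\oplus i}$ be the string $z$ with its $i$-th coordinate negated.

\begin{lem}\label{lem:edges}
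Let $P\colon\moo^{m}\to\R^{r}\setminus\{0\}$ have degree at most $d$. Then for uniformly random $z$,
\[
\sum_{i=1}^{m}\Exp\sigma(P(z),P(z^{\oplus i}))\le4d\sqrt{m}.
\]
\end{lem}

\begin{proof}
Put $u(z)=P(z)/\|P(z)\|$. Let $M$ be the adjacency matrix of the cube $\moo^{m}$, and define a symmetric matrix $M'$ by
\[
M'_{z,z'}=M_{z,z'}\langle u(z),u(z')\rangle.
\]
List the eigenvalues of $M$ and $M'$ as $\alpha_{1}\ge\dots\ge\alpha_{2^{m}}$ and $\beta_{1}\ge\dots\ge\beta_{2^{m}}$. Recall that $M\chi_{A}=(m-2|A|)\chi_{A}$.

Fix an index $t$, and write $\alpha_{t}=m-2j$. The functions $g(z)=\|P(z)\|\,h(z)$ with $\deg h\le j$ form a linear space of dimension $\binom{m}{0}+\dots+\binom{m}{j}\ge t$. For $g$ in this space, each component $gu_{c}=hP_{c}$ has degree at most $j+d$. Therefore,
\[
\langle g,M'g\rangle=\sum_{c=1}^{r}\langle gu_{c},M(gu_{c})\rangle\ge(m-2j-2d)\sum_{c=1}^{r}\langle gu_{c},gu_{c}\rangle=(\alpha_{t}-2d)\langle g,g\rangle.
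\]
By the Courant--Fischer theorem, $\beta_{t}\ge\alpha_{t}-2d$.

The cube is bipartite, so both spectra are symmetric about $0$. Applying the last inequality at $t$ and at $2^{m}+1-t$ gives $|\beta_{t}|\ge|\alpha_{t}|-2d$ for every $t$. It follows that $\beta_{t}^{2}\ge\alpha_{t}^{2}-4d|\alpha_{t}|$, the right-hand side being nonpositive when $|\alpha_{t}|\le2d$. The average of $\alpha_{t}^{2}$ over $t$ is $m$, and hence the average of $|\alpha_{t}|$ is at most $\sqrt{m}$. We conclude that
\[
\sum_{i=1}^{m}\Exp\langle u(z),u(z^{\oplus i})\rangle^{2}=2^{-m}\tr(M'^{2})\ge m-4d\sqrt{m}.\qedhere
\]
\end{proof}

\subsection{Stability under noise}

An \emph{$\eta$-noisy pair} $(Y,Y')$ is obtained by drawing $\rho\sim\Res_{\eta}$ and filling in its free variables twice, independently and uniformly. Equivalently, $Y$ is uniform, and $Y'$ results from negating each coordinate of $Y$ with probability $\eta/2$. We measure the change in a vector by
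\[
\Delta(a,b)=\frac{\|a-b\|^{2}}{1+\|a\|^{2}+\|b\|^{2}}\in[0,2].
\]

\begin{lem}\label{lem:noise}
Let $P\colon\cube\to\R^{r}$ have degree at most $d$, where $d\ge1$. Let $(Y,Y')$ be an $\eta$-noisy pair, $0<\eta\le1$. Then
\[
\Exp\Delta(P(Y),P(Y'))=O\left(d\sqrt{\eta}\,\log\frac{2+\|P\|_{2}^{2}}{\eta}\right).
\]
\end{lem}

\begin{proof}
For $\lambda>0$, the polynomial $P^{\lambda}=(P,\lambda)$ has degree at most $d$ and never vanishes. We first transfer Lemma~\ref{lem:edges} to noisy pairs by the random partition argument of Peres~\cite{Per04}.

Let $m=\lfloor2/\eta\rfloor\ge1/\eta$. Independently place each coordinate in one of $m$ blocks, with probability $\eta/2$ per block, or in no block with the remaining probability. For $x\in\cube$ and $z\in\moo^{m}$, obtain $x^{z}$ from $x$ by multiplying the coordinates of the $i$-th block by $z_{i}$, for all $i$. The map $z\mapsto P^{\lambda}(x^{z})$ has degree at most $d$. When $x$, $z$, and the blocks are random, $(x^{z},x^{z^{\oplus i}})$ is an $\eta$-noisy pair for each $i$. Averaging Lemma~\ref{lem:edges} over $x$ and the blocks, we get
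\begin{equation}\label{eq:noisy-direction}
\Exp\sigma(P^{\lambda}(Y),P^{\lambda}(Y'))\le\frac{4d}{\sqrt{m}}\le4d\sqrt{\eta}.
\end{equation}

Now let $a,b\in\R^{r}$, put $\mu=\max\{1,\|a\|,\|b\|\}$, and let $\lambda$ be the power of $2$ in $[\mu,2\mu)$. Then
\begin{align*}
\sigma((a,\lambda),(b,\lambda))&=\frac{\|a\|^{2}\|b\|^{2}-\langle a,b\rangle^{2}+\lambda^{2}\|a-b\|^{2}}{(\|a\|^{2}+\lambda^{2})(\|b\|^{2}+\lambda^{2})}\\
&\ge\frac{\|a-b\|^{2}}{4\lambda^{2}}\ge\frac{\Delta(a,b)}{16}.
\end{align*}
Hence, for every integer $J\ge0$,
\[
\Delta(a,b)\le16\sum_{j=0}^{J}\sigma((a,2^{j}),(b,2^{j}))+2\,\I[\max\{\|a\|,\|b\|\}>2^{J}].
\]
By~\eqref{eq:noisy-direction} and Markov's inequality, the expectation in the lemma is at most $64(J+1)d\sqrt{\eta}+4\cdot4^{-J}\|P\|_{2}^{2}$. Take $J=\lceil\log((2+\|P\|_{2}^{2})/\eta)\rceil$.
\end{proof}

\subsection{The restriction theorem}

Our potential function gives extra weight to long monomials. For a vector-valued function $R$ on a cube, define
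\[
w_{A}(R)=3^{|A|}\|\hat R(A)\|^{2},\qquad V(R)=\sum_{A\ne\varnothing}w_{A}(R),\qquad N(R)=1+\sum_{A}w_{A}(R).
\]
Since $\Var R\le V(R)$ and $t\mapsto t/(c+t)$ is increasing for $c>0$,
\begin{equation}\label{eq:var-vs-V}
\frac{\Var R}{1+\|R\|_{2}^{2}}\le\frac{V(R)}{N(R)}.
\end{equation}
The next lemma bounds the contribution of the short monomials to $V/N$. Note that the degree of $R$ plays no role in it.

\begin{lem}\label{lem:short}
Let $R$ be a vector-valued function on a cube. Let $\delta=\Exp\Delta(R(y),R(y'))$, where $y,y'$ are independent and uniform. Then
\[
\frac{1}{N(R)}\sum_{A\ne\varnothing}2^{1-|A|}w_{A}(R)\le\frac{1}{10}\cdot\frac{V(R)}{N(R)}+5000\,\delta.
\]
\end{lem}

\begin{proof}
We drop the argument $R$ from $w_{A},V,N$. Consider the random variables
\[
D=\|R(y)-R(y')\|,\qquad\qquad Z=1+\|R(y)\|^{2}+\|R(y')\|^{2}.
\]
Fact~\ref{fact:hyper} with $b=4$ gives $\|D\|_{4}\le2\|R-\hat R(\varnothing)\|_{4}\le2\sqrt{V}$ and $\|Z\|_{2}\le1+2\|R\|_{4}^{2}\le2N$. Two applications of the Cauchy--Schwarz inequality yield
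\[
2\Var R=\Exp D^{2}\le\left(\Exp\frac{D^{2}}{Z}\right)^{1/2}\left(\Exp D^{2}Z\right)^{1/2}\le\sqrt{\delta}\,\|D\|_{4}\,\|Z\|_{2}^{1/2}\le2\sqrt{2\delta VN}.
\]
By the same inequality,
\[
\sum_{A\ne\varnothing}2^{-|A|}w_{A}\le\sqrt{V}\Bigg(\sum_{A\ne\varnothing}4^{-|A|}w_{A}\Bigg)^{1/2}\le\sqrt{V\Var R}.
\]
The left-hand side in the lemma is thus at most $2^{5/4}(V/N)^{3/4}\delta^{1/4}$. To finish, apply the weighted arithmetic-geometric mean inequality $a^{3/4}b^{1/4}\le\frac{3}{4}\theta a+\frac{1}{4}\theta^{-3}b$ with $\theta=1/20$.
\end{proof}

We are ready for the main result of this section.

\begin{thm}\label{thm:restriction}
Let $P\colon\cube\to\R^{r}$ have degree at most $d$ and $\|P\|_{2}\le W$, where $d\ge1$ and $W\ge2$. Then for $0<\eta\le1$,
\[
\Exp_{\rho\sim\Res_{\eta}}\left[\frac{\Var P_{\rho}}{1+\|P_{\rho}\|_{2}^{2}}\right]=O\left(d\sqrt{\eta}\,\log\frac{W}{\eta}\right).
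\]
\end{thm}

\begin{proof}
The left-hand side is at most $1$, so we may assume that $\eta\le1/(2d)$. Define
\[
\Phi(P,\eta)=\Exp_{\rho\sim\Res_{\eta}}\frac{V(P_{\rho})}{N(P_{\rho})},\qquad\qquad\Psi(P,\eta)=\Exp\Delta(P(Y),P(Y')),
\]
where $(Y,Y')$ is an $\eta$-noisy pair. In view of~\eqref{eq:var-vs-V}, it suffices to bound $\Phi(P,\eta)$.

\medskip
\emph{Step 1: A polynomial of lower degree.} Draw $\rho\sim\Res_{\eta}$, and split its set $S$ of free variables into $S_{1}$ and $S_{2}$ by independent fair coins. Then $S_{1}$ contains each variable with probability $\eta/2$. Conditioned on $S_{1}$, the set $S_{2}$ contains each remaining variable independently with probability
\[
\eta'=\frac{\eta}{2-\eta}\in\left[\frac{\eta}{2},\frac{2\eta}{3}\right].
\]
Write $P=\sum_{B\subseteq S_{1}}P_{B}\chi_{B}$, where each $P_{B}$ depends only on the variables outside $S_{1}$. Collect the nonconstant terms into a single vector-valued polynomial in those variables,
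\[
P'=\left(3^{|B|/2}P_{B}\right)_{\varnothing\ne B\subseteq S_{1}},
\]
with $P'=0$ if $S_{1}$ is empty. This polynomial is determined by $P$ and $S_{1}$. It is either zero or of degree less than $\deg P$. By Parseval's identity,
\begin{equation}\label{eq:norm-growth}
\Exp_{S_{1}}\|P'\|_{2}^{2}\le\sum_{T}\|\hat P(T)\|^{2}\Exp_{S_{1}}3^{|T\cap S_{1}|}\le(1+\eta)^{d}\|P\|_{2}^{2}.
\end{equation}

\medskip
\emph{Step 2: The recurrence.} Let $\rho'$ be the restriction of the variables outside $S_{1}$ that leaves $S_{2}$ free and agrees with $\rho$ elsewhere. Conditioned on $S_{1}$, it has distribution $\Res_{\eta'}$. For $C\subseteq S_{2}$, the definition of $P'$ gives
\[
w_{C}(P'_{\rho'})=\sum_{\varnothing\ne B\subseteq S_{1}}w_{B\cup C}(P_{\rho}).
\]
Consequently, $N(P'_{\rho'})\le N(P_{\rho})$, and $V(P'_{\rho'})$ is the sum of $w_{A}(P_{\rho})$ over the sets $A$ that meet both $S_{1}$ and $S_{2}$. A nonempty set $A\subseteq S$ meets both with probability $1-2^{1-|A|}$. For every fixed $\rho$, we therefore have
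\[
\frac{V(P_{\rho})}{N(P_{\rho})}\le\Exp_{S_{1},S_{2}}\frac{V(P'_{\rho'})}{N(P'_{\rho'})}+\frac{1}{N(P_{\rho})}\sum_{A\ne\varnothing}2^{1-|A|}w_{A}(P_{\rho}).
\]
Bound the last term by Lemma~\ref{lem:short}, and average over $\rho$. After rearranging,
\begin{equation}\label{eq:recurrence}
\Phi(P,\eta)\le\frac{10}{9}\left(\Exp_{S_{1}}\Phi(P',\eta')+5000\,\Psi(P,\eta)\right).
\end{equation}

\medskip
\emph{Step 3: Iteration.} Starting from $P^{(0)}=P$ and $\eta_{0}=\eta$, repeat Step~1 to obtain random polynomials $P^{(j)}$ and rates $\eta_{j}\in[2^{-j}\eta,(2/3)^{j}\eta]$. The polynomial $P^{(d)}$ is constant, whence $\Phi(P^{(d)},\eta_{d})=0$. By~\eqref{eq:norm-growth}, we have $\Exp\|P^{(j)}\|_{2}^{2}\le\mathrm e^{3d\eta}W^{2}\le5W^{2}$ for all $j$. Lemma~\ref{lem:noise} and the concavity of the logarithm give
\[
\Exp\Psi(P^{(j)},\eta_{j})=O\left(d\sqrt{\eta}\left(\frac{2}{3}\right)^{j/2}\left(j+\log\frac{W}{\eta}\right)\right).
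\]
Unrolling~\eqref{eq:recurrence} shows that
\[
\Phi(P,\eta)\le5000\sum_{j=0}^{d-1}\left(\frac{10}{9}\right)^{j+1}\Exp\Psi(P^{(j)},\eta_{j}).
\]
Since $\frac{10}{9}\sqrt{2/3}<1$, this sum is $O(d\sqrt{\eta}\log(W/\eta))$.
\end{proof}

\section{Approximate inversion}\label{sec:inversion}

We now convert Theorem~\ref{thm:restriction} into pointwise inequalities between polynomials. We invert a polynomial in the $L_{2}$ sense, deduce that bounded independence fools rational functions, and then pass to the sign function.

\subsection{Inverting a polynomial}

\begin{thm}\label{thm:inverse}
Let $d\ge1$, $W\ge2$, $0<\delta\le1/2$, and $L=L(d,W,\delta)$. Let $Q\colon\cube\to\C$ have degree at most $d$, with $|Q|\ge1$ everywhere and $\|Q\|_{2}\le W$. Then there is a complex polynomial $q$ of degree $O(d^{2}L^{3}/\delta^{2})$ such that
\[
\|1-Qq\|_{2}^{2}\le\delta.
\]
\end{thm}

\begin{proof}
Set $\eta=(\delta/(KdL))^{2}$ for a large absolute constant $K$. Then $\log(W/\eta)=O(L+\log K)$. Moreover, $\|Q_{\rho}\|_{2}\ge1$ for all $\rho$. If $K$ is large enough, Theorem~\ref{thm:restriction} therefore gives
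\begin{equation}\label{eq:relative-variance}
\Exp_{\rho\sim\Res_{\eta}}\frac{\Var Q_{\rho}}{\|Q_{\rho}\|_{2}^{2}}\le2\Exp_{\rho\sim\Res_{\eta}}\frac{\Var Q_{\rho}}{1+\|Q_{\rho}\|_{2}^{2}}\le\frac{\delta}{4}.
\end{equation}

\medskip
\emph{Step 1: A smooth inverse.} For a set $S$ of variables and a point $x$, let $\rho$ be the restriction that leaves $S$ free and agrees with $x$ elsewhere. Define
\[
q_{S}(x)=\frac{\overline{\Exp Q_{\rho}}}{\|Q_{\rho}\|_{2}^{2}}.
\]
This function does not depend on the variables in $S$, and $|q_{S}|\le1/\|Q_{\rho}\|_{2}\le1$. On the subcube of $\rho$, the mean of $|1-Qq_{S}|^{2}$ equals
\[
1-\frac{|\Exp Q_{\rho}|^{2}}{\|Q_{\rho}\|_{2}^{2}}=\frac{\Var Q_{\rho}}{\|Q_{\rho}\|_{2}^{2}}.
\]
Let $q^{*}=\Exp_{S}q_{S}$, where $S$ contains each variable independently with probability $\eta$. By convexity and~\eqref{eq:relative-variance},
\begin{equation}\label{eq:smooth-inverse}
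\|1-Qq^{*}\|_{2}^{2}\le\Exp_{S}\|1-Qq_{S}\|_{2}^{2}\le\frac{\delta}{4}.
\end{equation}
The coefficient $\hat q_{S}(T)$ vanishes unless $S\cap T=\varnothing$, an event of probability $(1-\eta)^{|T|}$. By the Cauchy--Schwarz inequality, $|\widehat{q^{*}}(T)|^{2}\le(1-\eta)^{|T|}\Exp_{S}|\hat q_{S}(T)|^{2}$. Summing over $T$,
\begin{equation}\label{eq:decay}
\sum_{T}(1-\eta)^{-|T|}\,|\widehat{q^{*}}(T)|^{2}\le\Exp_{S}\|q_{S}\|_{2}^{2}\le1.
\end{equation}

\medskip
\emph{Step 2: Truncation.} Let $q$ consist of the terms of $q^{*}$ of degree at most $\ell$, with $\ell$ to be chosen. Put $b=2+\eta/2$ and $a=2+8/\eta$, so that $1/a+1/b=1/2$. Since $(b-1)(1-\eta)\le\mathrm e^{-\eta/2}$, Fact~\ref{fact:hyper} and~\eqref{eq:decay} imply that
\[
\|q^{*}-q\|_{b}^{2}\le\sum_{|T|>\ell}(b-1)^{|T|}\,|\widehat{q^{*}}(T)|^{2}\le\mathrm e^{-\eta\ell/2}.
\]
Fact~\ref{fact:hyper} also gives $\|Q\|_{a}\le(9/\eta)^{d/2}W$. By H\"older's inequality,
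\[
\|Q(q^{*}-q)\|_{2}\le\left(\frac{9}{\eta}\right)^{d/2}W\,\mathrm e^{-\eta\ell/4}.
\]
This is at most $\sqrt{\delta}/2$ for some
\[
\ell=O\left(\frac{\log(W/\delta)+d\log(9/\eta)}{\eta}\right)=O\left(\frac{L}{\eta}\right)=O\left(\frac{d^{2}L^{3}}{\delta^{2}}\right),
\]
where the second step uses~\eqref{eq:dlogL}. Together with~\eqref{eq:smooth-inverse}, this yields $\|1-Qq\|_{2}\le\sqrt{\delta}$.
\end{proof}

\begin{rem}\label{rem:barrier}
Theorem~\ref{thm:inverse} cannot hold with a degree bound that is polynomial in $d$ and independent of $W$. Let $T_{1},\dots,T_{s}$ be $\{0,1\}$-valued conjunctions on $s=2^{d}$ disjoint blocks of $d$ variables, and let $Q=1+K\sum_{j}T_{j}$. Suppose that for arbitrarily large $K$ there is a polynomial $q_{K}$ of degree less than $s$ with $\|1-Qq_{K}\|_{2}^{2}\le1/8$. The $q_{K}$ are bounded, so a subsequence converges to some $q$. This limit vanishes wherever some $T_{j}=1$. It is not identically zero, because $Q=1$ with probability at least $1/4$. When $q$ is expanded in the literals that vanish on the conjunctions, each of its monomials must involve all $s$ blocks. This contradicts $\deg q<s$.
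\end{rem}

\subsection{Rational functions}

\begin{thm}\label{thm:rational}
Let $d,W,\delta,L,Q$ be as in Theorem~\ref{thm:inverse}. Let $g$ be a complex polynomial of degree at most $d$ with $|g|\le|Q|$ on $\cube$. Then for some $k=O(d^{2}L^{3}/\delta^{2})$, every $k$-wise independent $X$ satisfies
\[
\left|\Exp\frac{g(X)}{Q(X)}-\Exp\frac{g(U)}{Q(U)}\right|\le2\delta.
\]
\end{thm}

\begin{proof}
Take $q$ from Theorem~\ref{thm:inverse}, and put $e=1-Qq$. Then $Qq(1+e)=(1-e)(1+e)=1-e^{2}$. At every point of the cube,
\[
\left|\frac{g}{Q}-gq(1+e)\right|=\left|\frac{g}{Q}\right||e|^{2}\le|e|^{2}.
\]
The functions $gq(1+e)$ and $|e|^{2}=e\overline{e}$ are polynomials of degree at most $k=2(d+\deg q)$. Each of them has the same mean under $X$ as under $U$, and the mean of $|e|^{2}$ is at most $\delta$. Hence both expectations in the theorem are within $\delta$ of the mean of $gq(1+e)$.
\end{proof}

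\subsection{The master theorem}

All of the theorems in the introduction are consequences of the following statement. It says that bounded independence determines the distribution of a polynomial down to a scale exponentially smaller than its norm.

\begin{thm}\label{thm:master}
Let $d\ge1$, $W\ge2$, $0<\epsilon\le1/2$, and $L=L(d,W,\epsilon)$. There is an integer $k=O(d^{2}L^{5}/\epsilon^{2})$, depending only on $d,W,\epsilon$, with the following property. For every $p\colon\cube\to\R$ of degree at most $d$ with $\|p\|_{2}\le W$ and every $k$-wise independent $X$,
\[
\Prob[p(X)\ge1]\le\Prob[p(U)>0]+\epsilon.
\]
\end{thm}

\begin{proof}
Put $\gamma=\epsilon/8$, $a=\gamma$, and $b=2W/\gamma$. Define functions of a real variable by
\[
r(t)=\frac{1}{\pi}\int_{a}^{b}\frac{t}{t^{2}+\lambda^{2}}\,d\lambda,\qquad\qquad h(t)=\gamma\left(1+\frac{t^{2}}{4W^{2}}\right).
\]
For $t>0$, the integral of $t/(t^{2}+\lambda^{2})$ over $(0,\infty)$ equals $\pi/2$. The ranges $\lambda<a$ and $\lambda>b$ contribute at most $a/t$ and $t/b$, respectively. For $t\ge1/2$, we have $a/t\le2h(t)$ and $t/b\le h(t)/2$. As $r$ is odd, it follows that $|r|\le1/2$ everywhere and
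\[
\left|r(t)-\frac{\sgn t}{2}\right|\le h(t)\qquad\text{whenever }|t|\ge\frac{1}{2}.
\]
Let $t=t(x)=p(x)-1/2$, so that $\|t\|_{2}\le2W$. Then at every point of the cube,
\begin{equation}\label{eq:step}
\I[p\ge1]\le\frac{1}{2}+r(t)+h(t)\le\I[p>0]+2h(t).
\end{equation}
The function $h(t)$ is a polynomial in $x$ of degree at most $2d$, with mean at most $2\gamma$.

It remains to fool $r(t)$. For $\lambda\in[a,b]$, consider $Q_{\lambda}=t/\lambda+\iu$. We have $|Q_{\lambda}|\ge1$, $\|Q_{\lambda}\|_{2}\le3W/\gamma$, and
\[
r(t)=\frac{1}{\pi}\int_{a}^{b}\operatorname{Re}\frac{1}{Q_{\lambda}}\;\frac{d\lambda}{\lambda}.
\]
Apply Theorem~\ref{thm:rational} to each $1/Q_{\lambda}$ with $\delta=\epsilon/(2\ln(b/a))$. Here $\ln(b/a)=O(L)$, and $L(d,3W/\gamma,\delta)=O(L)$ by~\eqref{eq:dlogL}. The independence required is thus $k=O(d^{2}L^{5}/\epsilon^{2})$, which we take to be at least $2d$. We obtain
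\[
|\Exp r(t(X))-\Exp r(t(U))|\le\frac{2\delta}{\pi}\ln\frac{b}{a}=\frac{\epsilon}{\pi}.
\]
Now take the expectation of the first inequality in~\eqref{eq:step} under $X$, and of the second under $U$. This gives
\[
\Prob[p(X)\ge1]\le\Prob[p(U)>0]+4\gamma+\frac{\epsilon}{\pi}\le\Prob[p(U)>0]+\epsilon.\qedhere
\]
\end{proof}

\begin{cor}\label{cor:anticoncentrated}
Let $p\colon\cube\to\R$ have degree at most $d$, with $\|p\|_{2}\le W$ and $\Prob[|p(U)|\le1]\le\epsilon$. Then for some $k=O(d^{2}L(d,W,\epsilon)^{5}/\epsilon^{2})$, every $k$-wise independent $X$ satisfies
\[
|\Prob[p(X)\ge0]-\Prob[p(U)\ge0]|\le2\epsilon.
\]
\end{cor}

\begin{proof}
Theorem~\ref{thm:master}, applied to $1+p$ and to $1-p$, gives
\begin{align*}
\Prob[p(X)\ge0]&\le\Prob[p(U)>-1]+\epsilon\le\Prob[p(U)\ge0]+2\epsilon,\\
\Prob[p(X)<0]&\le\Prob[p(U)<1]+\epsilon\le\Prob[p(U)<0]+2\epsilon.\qedhere
\end{align*}
\end{proof}

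\section{Main results}\label{sec:main}

We now derive the four theorems of the introduction. Their bounds on $k$ are insensitive to a constant factor in $\epsilon$, so it is enough to prove each of them with error $O(\epsilon)$.

\subsection{Weakly approximable functions}

\begin{proof}[Proof of Theorem~\ref{thm:MAIN}]
Let $g$ be a polynomial of degree at most $d$ with $\|f-g\|_{\infty}\le1-1/W$, and put $p=Wg$. Then $1\le fp\le2W$ everywhere. In particular, $\|p\|_{2}\le2W$, and the conditions $f=1$, $p\ge1$, and $p>0$ are equivalent. Theorem~\ref{thm:master} gives $\Prob[f(X)=1]\le\Prob[f(U)=1]+\epsilon$. The same argument applies to $-f$. Hence $|\Exp f(X)-\Exp f(U)|\le2\epsilon$.
\end{proof}

\subsection{Gaussian space}

The master theorem does not involve the number of variables. We can therefore transfer it to Gaussian space by the central limit theorem.

\begin{proof}[Proof of Theorem~\ref{thm:MAIN-gauss}]
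We may assume that $p$ is not constant. By Fact~\ref{fact:CW}, we can scale $p$ so that
\begin{equation}\label{eq:gauss-scaling}
\Prob[|p(G)|\le2]\le\epsilon,\qquad\qquad\left(\Exp(|p(G)|+2)^{2}\right)^{1/2}<W
\end{equation}
for some $W=(d/\epsilon)^{O(d)}$. Let $k$ be the integer from Theorem~\ref{thm:master}. Since $L(d,W,\epsilon)=O(d\log(d/\epsilon))$, it has the claimed size.

For $x\in\moo^{n\times M}$, define $y(x)\in\R^{n}$ by $y_{i}(x)=M^{-1/2}\sum_{j=1}^{M}x_{ij}$. Let $G_{M}=y(U)$. As $M\to\infty$, the vector $G_{M}$ converges to $G$ in distribution and in every moment. For large $M$, the polynomial $p(y(x))+2$ thus has $L_{2}$ norm at most $W$. By Theorem~\ref{thm:master} and Fact~\ref{fact:duality}, the function $\I[p(y(x))\ge-1]$ is bounded above by a polynomial in $x$ of degree at most $k$ whose mean is at most $\Prob[p(G_{M})>-2]+\epsilon$.

Average this polynomial over the permutations of each row of $x$. By the symmetrization argument of Minsky and Papert~\cite{MP69}, the result has the form $q_{M}(y(x))$ for a polynomial $q_{M}$ on $\R^{n}$ of degree at most $k$. So,
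\begin{align}
q_{M}(y)&\ge\I[p(y)\ge-1]\qquad\text{for all }y\text{ in the support of }G_{M},\label{eq:qM-pointwise}\\
\Exp q_{M}(G_{M})&\le\Prob[p(G_{M})\ge-2]+\epsilon.\label{eq:qM-mean}
\end{align}
The random variable $q_{M}(G_{M})$ is nonnegative and has mean at most $2$. By~\eqref{eq:2-vs-1}, its second moment is at most $4\cdot9^{k}$. The Gram matrix of the monomials of degree at most $k$ under $G_{M}$ converges to their Gram matrix under $G$, which is positive definite. Hence the coefficients of $q_{M}$ stay bounded, and a subsequence converges to a polynomial $q$ of degree at most $k$.

Every point of $\R^{n}$ is a limit of points from the supports of the $G_{M}$. It follows from~\eqref{eq:qM-pointwise} and the continuity of $p$ that $q\ge\I[p\ge0]$ on all of $\R^{n}$. Since the set $\{p\ge-2\}$ is closed,~\eqref{eq:qM-mean} gives $\Exp q(G)\le\Prob[p(G)\ge-2]+\epsilon$. Using~\eqref{eq:gauss-scaling}, we conclude that
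\[
\Prob[p(Y)\ge0]\le\Exp q(Y)=\Exp q(G)\le\Prob[p(G)\ge0]+2\epsilon.
\]
The same bound holds for $-p$, and $\Prob[p(G)=0]=0$. This proves the matching lower bound.
\end{proof}

\subsection{Arbitrary weights on the cube}

Here we combine Corollary~\ref{cor:anticoncentrated} with a regularity argument in the style of Diakonikolas et al.~\cite{DSTW14}, which we include for completeness. Call a polynomial $p\colon\cube\to\R$ \emph{$\tau$-regular} if it is not identically zero and $\Inf_{i}p\le\tau\|p\|_{2}^{2}$ for all $i$.

\begin{lem}\label{lem:regular}
Let $p$ be a nonzero polynomial on $\cube$ of degree at most $d$, and let $0<\tau\le1$. There is a set $H$ of at most $32d^{2}81^{d}/\tau^{2}$ variables such that a uniformly random assignment to $H$ makes $p$ $\tau$-regular with probability at least $9^{-d}/8$.
\end{lem}

\begin{proof}
Normalize $\|p\|_{2}=1$, so that $\sum_{i}\Inf_{i}p\le d$. Put $\theta=\tau^{2}/(32d\cdot81^{d})$ and $H=\{i:\Inf_{i}p>\theta\}$. Then $|H|\le d/\theta$. Let $\rho$ be a uniformly random assignment to $H$.

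Each of the quantities $\|p_{\rho}\|_{2}^{2}$ and $\Inf_{i}p_{\rho}$, for $i\notin H$, is the squared Euclidean norm of a vector-valued polynomial in $\rho$ of degree at most $d$. Their means are $1$ and $\Inf_{i}p$, respectively. By Fact~\ref{fact:hyper}, their second moments are at most $9^{d}$ times their squared means. The Paley--Zygmund inequality gives $\Prob[\|p_{\rho}\|_{2}^{2}\ge1/2]\ge9^{-d}/4$, and Markov's inequality gives
\[
\Prob\left[\max_{i\notin H}\Inf_{i}p_{\rho}>\frac{\tau}{2}\right]\le\frac{4\cdot9^{d}}{\tau^{2}}\sum_{i\notin H}(\Inf_{i}p)^{2}\le\frac{4\cdot9^{d}d\theta}{\tau^{2}}=\frac{9^{-d}}{8}.
\]
The lemma follows by subtracting the second probability from the first.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:MAIN-weights}]
Put $\alpha=(c\epsilon/d)^{d}$ and $\tau=(\epsilon/8)(c\epsilon/d)^{8d}$, where $c>0$ is a small absolute constant. We claim that every $\tau$-regular polynomial $g$ of degree at most $d$ satisfies
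\begin{equation}\label{eq:regular-anti}
\Prob[|g(U)|\le\alpha\|g\|_{2}]\le\epsilon.
\end{equation}
Normalize $\|g\|_{2}=1$. If $\Var g\le\epsilon/8$, then $|\Exp g|>0.96$, and Chebyshev's inequality gives $\Prob[|g(U)|\le1/2]\le\epsilon$. Otherwise, all influences are at most $(8\tau/\epsilon)\Var g$. Facts~\ref{fact:CW} and~\ref{fact:MOO} then bound the probability in~\eqref{eq:regular-anti} by $O(d\alpha^{1/d}+d(8\tau/\epsilon)^{1/(8d)})=O(c\epsilon)$. This proves the claim.

We now build a decision tree for $p$. If the current restriction of $p$ is zero or $\tau$-regular, we stop. If not, we query the set given by Lemma~\ref{lem:regular}. After $\lceil8\cdot9^{d}\ln(1/\epsilon)\rceil$ rounds, we stop in any case. The tree has depth $D=(d/\epsilon)^{O(d)}$. With probability at least $1-\epsilon$, a uniformly random input reaches a leaf at which the restricted polynomial is zero or $\tau$-regular.

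Let $k_{0}=\poly(d/\epsilon)$ be the independence required by Corollary~\ref{cor:anticoncentrated} for $W=1/\alpha$, and let $X$ be $(D+k_{0})$-wise independent. Then $X$ reaches every leaf with the same probability as $U$. Conditioned on the leaf, its unqueried coordinates are $k_{0}$-wise independent. A leaf with the zero polynomial contributes no error. At a leaf with a $\tau$-regular polynomial $g$, the error is at most $2\epsilon$, by~\eqref{eq:regular-anti} and Corollary~\ref{cor:anticoncentrated} applied to $g/(\alpha\|g\|_{2})$. The total error is at most $3\epsilon$.
\end{proof}

\subsection{Circuits with majority gates}

\begin{proof}[Proof of Theorem~\ref{thm:MAIN-circuits}]
Implied constants in this proof depend on the depth $h$. By Fact~\ref{fact:beigel}, we can write $f=\sgn g$ with
\[
g=\theta+C_{1}+C_{2}+\dots+C_{s}.
\]
Here $s=2^{m^{O(1)}}$, the constant $\theta\in\{-1/2,1/2\}$ breaks ties, and each $C_{j}\colon\cube\to\moo$ is computed by a constant-depth circuit of size $2^{m^{O(1)}}$ with AND, OR, and NOT gates. Note that $|g|\ge1/2$ everywhere.

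By Facts~\ref{fact:braverman} and~\ref{fact:duality}, there are polynomials $q_{j}\ge C_{j}$ of degree at most $D=(m\log(1/\epsilon))^{O(1)}$ with $\Exp[q_{j}(U)-C_{j}(U)]\le\epsilon/(2s)$. Put
\[
p=2(\theta+q_{1}+q_{2}+\dots+q_{s}).
\]
Then $p\ge2g$ everywhere, and $p-2g$ has mean at most $\epsilon$. If $f(x)=1$, then $p(x)\ge1$. If $f(x)=-1$ and $p(x)>0$, then $p(x)-2g(x)>1$. By Markov's inequality,
\[
\Prob[p(U)>0]\le\Prob[f(U)=1]+\epsilon.
\]
Moreover, $\|p\|_{1}\le2s+2$, so that $\|p\|_{2}\le3^{D}(2s+2)$ by~\eqref{eq:2-vs-1}. Theorem~\ref{thm:master} therefore applies to $p$ with $k=(m\log(1/\epsilon))^{O(1)}/\epsilon^{2}$. For every $k$-wise independent $X$,
\[
\Prob[f(X)=1]\le\Prob[p(X)\ge1]\le\Prob[p(U)>0]+\epsilon\le\Prob[f(U)=1]+2\epsilon.
\]
Applying the same argument to $-f=\sgn(-g)$ completes the proof.
\end{proof}

\end{document}
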